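# Braid groups on many strands have transcendental growth series

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$, the growth series of the braid group $B_n$ in the Artin generators is transcendental. Consequently $B_n$ has no regular geodesic normal form in these generators. The language of all shortest words is also not regular. Along the way we prove that every finitely generated acylindrically hyperbolic group has purely exponential growth for every finite generating set.

## 1. Introduction

Let $\ell(g)$ be the length of $g\in B_n$ in the Artin generators $\sigma_i^{\pm1}$, and put
$$F_n(\zeta)=\sum_{g\in B_n}\zeta^{\ell(g)}.$$

For positive braids, and for Artin–Tits monoids in general, counting by length is governed by a finite automaton. Abbes, Gouëzel, Jugé and Mairesse [AGJM] use this to describe large random elements. It has long been open whether the braid *group* has such a structure.

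Charney [C] proved that the growth series is rational for the Garside generators. For the Artin generators, rational growth and regularity of the shortest words are known for $B_3$ (Sabalka [S]), for dihedral Artin groups (Mairesse–Mathéus [MaM]), and for Artin groups of large type (Holt–Rees [HR]). Both questions were open for every $B_n$ with $n\ge4$; see [J, AM] and the experiments in [F]. Jugé [J] calls the existence of a regular geodesic normal form "a famous open question". We answer all three questions negatively.

**Theorem A.** There is $n_0$ such that, for every $n\ge n_0$:

1. $F_n$ is not an algebraic function.
2. The language of shortest words in the Artin generators of $B_n$ is not regular.

By part 1, $B_n$ has no regular, or even unambiguous context-free, geodesic normal form in these generators. In particular it is not shortlex automatic in them. Our $n_0$ is very large, and small cases such as $B_4$ remain open.

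The proof uses a counting estimate that settles a second problem, recorded as open by Ding and Yang [DY].

**Theorem B.** Let $G$ be an acylindrically hyperbolic group with any finite symmetric generating set. Let $s_m$ be the number of elements of length $m$, and let $\rho^{-1}=\lim s_m^{1/m}$. Then there is $C$ such that $\rho^{-m}\le s_m\le C\rho^{-m}$ for all $m$.

This covers mapping class groups of closed surfaces of genus at least 2 and outer automorphism groups of nonabelian free groups. Ding and Yang show that, for acylindrically hyperbolic groups, purely exponential growth implies transcendence of the conjugacy growth series. Together with their result, Theorem B therefore proves the conjecture of Antolín and Ciobanu [AC] that this series is always transcendental.

**Method.** Let $\Delta$ be the half twist. We count braids one coset $g\langle\Delta\rangle$ at a time. Shortest coset representatives factor uniquely into freely chosen blocks (§6). The diameter of the set of minimizers of $k\mapsto\ell(g\Delta^k)$ is additive over blocks, so it contributes a meromorphic term to $F_n$. However, certain braids have near-minimizers arbitrarily far beyond their minimizers (§5). These contribute a further term, which grows faster than a simple pole by at most a squared logarithm (§7). No algebraic function behaves this way.

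Several ideas are borrowed: counting with separators [FS, Y], blocking braids [CW], heavy cables crossed by a light strand [PR], and renewal at cone points [CIV]. Estimate (6.2) is a case of the growth gap theorem of [DY]; we include a short proof.

Throughout, $C$ and $c$ denote large and small positive constants, which may change from line to line.

## 2. Counting in acylindrically hyperbolic groups

Let $G$ act non-elementarily and acylindrically on a hyperbolic geodesic space $X$. Fix $o\in X$ and a loxodromic element $w$. In expressions involving $X$ we identify $g$ with $go$. Write $\|g\|=d_X(1,g)$, write $[x,y]$ for a geodesic of $X$, and write $(x|y)_z$ for the Gromov product.

Let $\pi(g)$ be the least integer $i$ minimizing $d_X(w^i,g)$. This map is coarsely Lipschitz. If $|\pi(x)-\pi(y)|\ge C$, then $[x,y]$ passes within $C$ of every $w^i$ with $i$ between $\pi(x)$ and $\pi(y)$.

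Call $g$ **$K$-free** if no $p\in G$ satisfies both $\pi(p^{-1})\le-K$ and $\pi(p^{-1}g)\ge K$. In this section $|g|$ denotes word length.

**Lemma 1.** For $A\ge1$ and all large $K$,
$$\text{(a)}\quad\sum_{\|g\|\le A}\rho^{|g|}\le CA,\qquad\qquad\text{(b)}\quad\sum_{g\ K\text{-free}}\rho^{|g|}\le e^{CK}.$$

*Proof.* Choose $s$ such that $\langle w\rangle o$ and $s^{-1}\langle w\rangle o$ have no common end. For each $g$, one of $\pi(g),\pi(sg)$ is uniformly bounded. Apply this to $g$ and $g^{-1}$, first multiplying $g$ by a fixed power of $w$ if necessary to make $\|g\|$ large. We obtain a finite set $P$ and elements $\hat g\in PgP$ with $|\pi(\hat g^{\pm1})|\le C$ and with $\|\hat g\|$ larger than a prescribed constant.

Let $Y\subset G$ be finite. For $(g_1,\dots,g_r)\in Y^r$, form
$$z=\hat g_1w^{3K}\cdots\hat g_rw^{3K}.$$
The corresponding broken geodesic has long sides and bounded Gromov products at its corners. It therefore stays within a constant $C_0$ of $[1,z]$, and its corners occur in order.

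Call $p\in G$ a *candidate* if $p$ and $pw^{3K}$ lie within $C_0$ of $[1,z]$, in this order. Two candidates $p,p'$ projecting to the same unit segment satisfy $d_X(pw^i,p'w^i)\le C$ for $0\le i\le3K$. By acylindricity, there are at most $C$ candidates per unit segment, uniformly for large $K$.

The tuple $(\hat g_i)$ is determined by the set of $r$ candidates $\hat g_1w^{3K}\cdots\hat g_i$. So if every $z$ has at most $Mr$ candidates, then for $\rho/2<\zeta<\rho$,
$$\zeta^{CKr}\Big(\sum_{g\in Y}\zeta^{|g|}\Big)^r\le C^r\binom{Mr}{r}\sum_{z\in G}\zeta^{|z|}.$$
Take $r$th roots, let $r\to\infty$, and then let $\zeta\to\rho$. This gives $\sum_Y\rho^{|g|}\le Me^{CK}$.

For (a), fix $K$; then $M\le CA$. For (b), every candidate lies within $CK$ of a corner, since otherwise some $g_i$ would not be $K$-free. Thus $M\le CK$. ∎

**Proof of Theorem B.** Put $a_m=s_m\rho^m$. Submultiplicativity gives $a_m\ge1$ and $\sqrt{a_m}\le(a_i+a_{m-i})/2$ for $0\le i\le m$. Average over $i$. Since $\|g\|\le C|g|$, Lemma 1(a) gives
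$$\sqrt{a_m}\le\frac1{m+1}\sum_{i=0}^ma_i\le C.\qquad∎$$

## 3. A rigid braid

Let $e(g)$ be the exponent sum of a braid $g$, and let $\nu(g)$ be the least number of negative letters in a word for $g$. Then $\ell=e+2\nu$. Let $c_{ij}(g)$ be the signed number of crossings of the strands starting at $i$ and $j$. Then
$$\ell(g\Delta^k)\ge\sum_{i<j}|c_{ij}(g)+k|.\tag{3.1}$$

Conjugation by $\Delta$ is the automorphism $\tau:\sigma_i\mapsto\sigma_{n-i}$. A factor $\Delta$ can therefore be moved through a word and used to cancel any one negative letter. In particular $\nu(g\Delta)\le\nu(g)$.

We use the following standard facts [E, Ch. 9]. Write $g\preceq g'$ if $g^{-1}g'$ is positive. This is a lattice order, invariant under right multiplication by $\Delta$. The positive divisors of $\Delta$ are the positive braids in which each pair of strands crosses at most once. For positive $g,g'$, we have $gg'\wedge\Delta=g(g'\wedge\Delta)\wedge\Delta$.

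Let $\Gamma$ be the graph on $B_n/\langle\Delta\rangle$ with metric
$$d(g,g')=\min_k\ell(g^{-1}g'\Delta^k).$$
A word, read from a braid, defines a path in $\Gamma$. **From now on, a word or path is called geodesic if it is geodesic in $\Gamma$.** The *excess* of a path is its length minus the distance between its ends. The excesses of edge-disjoint subpaths sum to at most the excess of the whole path.

For a word $u$ of length $|u|$, put $f_u(k)=\ell(u\Delta^k)-|u|$. Then
$$f_{uv}(k+l)\le f_u(k)+f_v(l),\qquad |k|-2|u|\le f_u(k)\le|k|\tbinom n2.\tag{3.2}$$
If $u$ is geodesic, then $f_u\ge0=f_u(0)$. In that case let $k^-(u)$ and $k^+(u)$ be the smallest and largest zeros of $f_u$, and put $D(u)=k^+(u)-k^-(u)$.

Assume $n\ge5$, and set
$$w=\sigma_1^2\sigma_2^2\cdots\sigma_{n-2}^2\;\sigma_{n-1}^2\sigma_{n-2}^2\cdots\sigma_2^2.$$
The word $w$ is not a proper power, and $\tau(w)$ is its cyclic shift by half a period. The *axis* is the path $\cdots www\cdots$ through $1$.

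**Lemma 2.**

- (a) Every subword $v$ of a power of $w$ satisfies $f_v(k)\ge2|k|$. Each segment of the axis is the unique geodesic between its ends.
- (b) For $a\ge1$ we have $d(g,w^ag)\ge a|w|$, with equality only if $g$ lies on the axis.
- (c) The braid $w$ is pseudo-Anosov.

*Proof.* At most $n-1$ pairs of strands cross in $v$, and $\binom n2-2(n-1)\ge2$. So (3.1) gives $f_v(k)\geq 2|k|$. No braid relation applies to $v$, so it is the only positive word for its braid. This proves (a).

The same use of (3.1) gives the inequality in (b), and shows that equality forces $g^{-1}w^ag$ to be positive. Assume this. The largest $k$ with $\Delta^k\preceq w^jg$ is nondecreasing in $j$ and at most $c_{1n}(g)$. Replacing $g$ by some $w^jg\Delta^{-k}$, we may assume that $g$ is positive and that $\Delta\not\preceq w^jg$ for all $j\ge0$.

For a positive braid $y$, let $Z(y)$ be the set of pairs that do not cross in $y\wedge\Delta$. Two rules govern the passage from $y$ to $\sigma_i^2y$:

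- Pairs disjoint from $\{i,i+1\}$ remain in $Z$.
- If $l\notin\{i,i+1\}$ and one of $\{i,l\},\{i+1,l\}$ is in $Z(y)$, then both are in $Z(\sigma_i^2y)$.

Both follow from $\sigma_i^2y\wedge\Delta\preceq\sigma_i^2(y\wedge\Delta)$. For the second rule, delete all but the three strands concerned. Up to symmetry, the right side becomes $\sigma_1^2$, $\sigma_1^3$, $\sigma_1^2\sigma_2$ or $\sigma_1^3\sigma_2$. The meet of each with the three-strand half twist is $\sigma_1$.

Build $w^jg$ by adding squares on the left. The set $Z(wg)$ is nonempty and omits $\{1,2\}$. It is not $\{\{2,3\}\}$, since then $\Delta\preceq\sigma_2wg$. So it contains a nonadjacent pair, or a pair $\{i,i+1\}$ with $i\ge3$. In the latter case, adding $\sigma_2^2,\dots,\sigma_{i-1}^2$ produces the nonadjacent pair $\{i-1,i+1\}$.

By the rules, nonadjacent pairs never leave $Z$, and eventually all of them belong to it. After that, $\{i,i+1\}$ enters whenever $\sigma_{i\pm1}^2$ is added, and can leave only when $\sigma_i^2$ is added. So eventually the meet with $\Delta$ is just the generator whose square was added last. Consequently, for some $j_0$, every positive word for $w^{j+j_0}g$ begins with $w^j$. Since $g\preceq w^{aj}g$ for all $j\geq0$, the braid $g$ is a prefix of a power of $w$. This proves (b).

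In $B_n/\langle\Delta^2\rangle$, the element $w$ has infinite order by (a), and its nontrivial powers have virtually cyclic centralizers by (b). A reducible element of infinite order has a nontrivial power lying in a subgroup $\mathbb Z^2$. This proves (c). ∎

## 4. Paths that must meet the axis

Let $X$ be the curve graph of the $n$-punctured disc, and let $o$ be the round curve around punctures $2,\dots,n-1$. Since $\Delta$ fixes $o$, we get a Lipschitz map $\Gamma\to X$. We use these results.

- The graph $X$ is hyperbolic, and pseudo-Anosov elements are loxodromic [MM1]. The non-elementary action of $B_n/\langle\Delta^2\rangle$ is acylindrical [B].
- If every vertex of a geodesic of $X$ cuts a proper subsurface $Y$, then the subsurface distance $d_Y$ between its ends is uniformly bounded [MM2].
- For each large threshold, $d(x,y)$ is comparable, up to additive and multiplicative constants, to the sum of those $d_Y(x,y)$ that exceed the threshold [MM2]. The whole surface is included in the sum.

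Word length in $B_n/\langle\Delta^2\rangle$ differs boundedly from $d(1,\cdot)$. So §2 applies to $\Gamma$, with the element $w$ of §3.

Given a geodesic of $X$, the *height* $h(x)$ is the arclength coordinate of a point on it closest to $x$. Height changes boundedly along each edge of $\Gamma$.

**Lemma 3.** If $\max(h(x),h(y))+C\le\min(h(x'),h(y'))$, then
$$d(x,y)+d(x',y')\le C\big(d(x,x')+d(y,y')\big).$$

*Proof.* By hyperbolicity, $[x,y]$ and $[x',y']$ are more than 2 apart. Every proper subsurface $Y$ is therefore cut by all vertices of one of them, so one of $d_Y(x,y),d_Y(x',y')$ is bounded. Hence both are at most $d_Y(x,x')+d_Y(y,y')+C$. The same bound holds for $d_X$, since $[x,x']$ and $[y,y']$ pass close to a common point. Apply the distance formula. ∎

Fix $L$ larger than the height gap required in Lemma 3 plus the largest change of height along an edge.

**Lemma 4.** If a path from $x$ to $y$ has length $m$ and excess $E$, and passes through $z$, then $(x|y)_z\le C(E+\log(m+2))$.

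*Proof.* Measure height along $[z,y]$, starting from $z$. Follow the path from $z$ in each direction until the height first reaches $jL$. This is possible for $jL\le(x|y)_z-C$. Let $m_j$ be the length of the resulting subpath. These lengths strictly increase, and Lemma 3 gives $m_j-E\le C(m_{j+1}-m_j)$. So $m_j-E$ grows exponentially once $j>E$. ∎

We next compare two paths $\alpha,\beta$ that start at height at most $-JL$ and reach height $JL$. Let $\alpha_j,\beta_j$ be their first vertices of height at least $jL$. Let $A_j,B_j$ be their lengths between the indices $-j$ and $j$, and put $r_j=d(\alpha_j,\beta_j)$. For $0\le j<J$, Lemma 3 gives
$$r_j+r_{-j}\le C(A_{j+1}-A_j+B_{j+1}-B_j).\tag{4.1}$$

Suppose $\beta$ has excess at most $E$ between $\beta_{-J}$ and $\beta_J$. Then $B_j\le A_j+r_j+r_{-j}+E$. Hence $B_j\le\theta B_{j+1}+A_{j+1}+E$, where $\theta=C/(C+1)<1$. Iterating gives
$$B_j\le\theta^{J-j}B_J+\sum_{i=j}^{J-1}\theta^{i-j}(A_{i+1}+E).\tag{4.2}$$

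If both paths run from $x$ to $y$, and height is measured along $[x,y]$, then (4.2) holds for arbitrarily large $J$ with the following convention. Put $\alpha_j=\beta_j=x$ when $jL<h(x)+L$, and $\alpha_j=\beta_j=y$ when $jL>h(y)-L$. For these indices $r_j=0$.

**Lemma 5.** There is $C_1$ such that the following hold for integers $K\ge C_1(E+\log(m+2))$. Let $\beta$ have length at most $m$ and excess at most $E$.

- (a) If $\beta$ goes from $\pi\le-K$ to $\pi\ge K$, it visits some $w^i$ with $|i|\le K$.
- (b) The same conclusion holds if another path with the same ends, and the same bounds on length and excess, follows the axis from $w^{-2K}$ to $w^{2K}$.

*Proof.* (a) Let $\alpha$ be the axis, and measure height along $[w^{-K},w^K]$ with $h(1)=0$. Take $J=\lfloor cK\rfloor$ for a small $c$, and $j=\lfloor J/2\rfloor$. Since $A_i\le C(i+1)$, (4.2) gives $B_j\le Cj$. Then (4.1) gives $\sum_{|i|<j}r_i\le Cj$.

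So at least half of these vertices $\beta_i$ lie within bounded distance of $\alpha_i$. By the pigeonhole principle, $\beta$ visits in order at least $j/C$ vertices $w^{a_1}g,w^{a_2}g,\dots$, with $a_1<a_2<\cdots$ and a single $g$ of bounded length.

By Lemma 2(b), the subpath between consecutive visits has length at least $(a_{t+1}-a_t)|w|$. The total surplus over these bounds is at most $E+2\ell(g)$. For large $C_1$, one subpath has no surplus. Then $g$ lies on the axis, and this subpath follows the axis for at least a full period.

(b) Apply Lemma 4 to the other path at $w^{-2K}$ and $w^{2K}$. It shows that the ends satisfy the hypothesis of (a). ∎

## 5. Distant near-minimizers

### A failure of convexity

**Lemma 6.** There are $Q_0$ and $\gamma\in B_{Q_0}$ such that $\psi(k)=\nu(\gamma\Delta^k)$ satisfies
$$\kappa:=2\psi(1)-\psi(0)-\psi(2)>0.$$

*Proof.* It suffices to find $\gamma$ for which $\psi$ is not convex, since we can then multiply by a power of $\Delta$.

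Consider the plane with three punctures $1,2,3$ on a horizontal line. We call their strands *wires*. Let $\delta_0$ be the round curve around $1$ and $2$.

The half twist of the wires has two positive words. At each stage of either word, pull back the vertical line through wire 3 to the initial punctured plane. This gives finitely many lines. If wire 3 is in an extreme position, the line is isotopic to the initial one, which misses $\delta_0$. Otherwise the line separates punctures 1 and 2, so it meets $\delta_0$ essentially.

Twist $\delta_0$ about the round curve around $2$ and $3$, and then apply a high power of the twist about $\delta_0$. Call the result $\delta$. Its intersection number $I>0$ with the initial line does not depend on this power. Its intersection numbers with the lines meeting $\delta_0$ essentially tend to infinity. We may thus assume that $\delta$ has intersection number at least $I$ with every line in our list.

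Add a strand 0 on the left. Let $v\in B_4$ push it positively around a loop freely homotopic to $\delta$, with the wires fixed. This braid is conjugate to $\sigma_1\sigma_2^2\sigma_1$. So $v^P\Delta^{k_0}$ is positive for all $P\geq1$, with $k_0\ge2$ independent of $P$.

The braid $v^P$ has a word with no crossings between wires, with $O(P)$ crossings in all, and with $PI/2+O(1)$ negative crossings between strands 0 and 3. Here we use $c_{03}(v)=0$.

We claim that *any word for $v^P\Delta$ without negative crossings between wires has at least $PI/2-O(1)$ negative crossings between strands 0 and 3.*

In such a word the wires cross exactly three times. Pull the motion of strand 0 back to the fixed punctured plane. It splits into four paths, and on each path crossings with wire 3 are intersections with one line from our list. Lift to the hyperbolic universal cover and project to the axis of $\delta$. The four paths together advance $P-O(1)$ periods. Each listed line has at least $I$ lifted arcs crossing this axis essentially per period, and each such arc has bounded projection. A path advancing $t$ periods must therefore cross at least $tI-O(1)$ of them. This gives at least $PI-O(1)$ crossings. Their signed sum is 1, which proves the claim.

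Put $M=P^3$. Obtain $\gamma$ from $v^P$ by replacing strands $0,1,2,3$ by parallel cables of sizes $1,M,M,PM$. Then
$$\psi(k_0)=0,\qquad\psi(0)\le PM(PI/2+C).$$

Given a word for $\gamma\Delta$, keep one uniformly random strand from each cable. This gives a word for $v^P\Delta$. Weight each negative crossing by the product of the two cable sizes. The expected total weight is at most the original number of negative letters. So for large $P$, the claim gives
$$\psi(1)\ge\min\{M^2,\ PM(PI/2-C)\}=PM(PI/2-C).$$
For large $P$ this exceeds $(1-1/k_0)\psi(0)$, so $\psi$ is not convex. ∎

### A chain of copies

Fix this $\gamma$, and put
$$\Lambda=\tbinom{Q_0}2,\qquad\mu=\psi(0)-\psi(2),\qquad Q=6\Lambda+3.$$
The function $\psi$ is nonincreasing and $\Lambda$-Lipschitz. Hence $\kappa\le\Lambda$ and $0\le\mu\le2\Lambda$. Regard $\gamma$ as a braid on the first $Q_0$ of $Q$ strands. Then $\nu(\gamma\Delta_Q^k)\ge\psi(k)$, with equality for $k\ge0$.

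Divide $3Q$ strands into left, middle and right groups of size $Q$. Choose $\lambda_1,\dots,\lambda_T\in\{0,3\Lambda,3\Lambda+1\}$ with $\lambda_1=\lambda_T=0$, and a large multiple $p$ of 8. Define
$$g=(\eta_1\gamma_1S_1)\cdots(\eta_{T-1}\gamma_{T-1}S_{T-1})\,\eta_T\in B_{3Q},$$
where the factors are as follows.

- $\eta_t$ is $(\sigma_1\sigma_3\cdots\sigma_{2\lambda_t-1})^{-1}$ on the middle group.
- $\gamma_t$ is $\gamma$ on the right group for odd $t$, and on the left group for even $t$.
- $S_t$ acts on the two groups not carrying $\gamma_t$. It interleaves them by a positive shuffle, applies the $2Q$-strand word $w^p$, and then applies the shuffle word in reverse. In the interleaving, the $i$th strand of the first group immediately precedes the $i$th strand of the second.

Thus $S_t$ is positive and pure, and has no crossing within a group.

Put $\chi_t(x)=\nu(\eta_t\Delta_Q^x)$. This equals $0$ for $x\ge1$, and $\lambda_t+|x|\binom Q2$ for $x\le0$. For $x\in\mathbb Z^T$, let
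$$V(x)=\sum_{t<T}\psi(x_t+x_{t+1})+\sum_{t\le T}\chi_t(x_t).$$
Call $x$ *admissible* if $x\in\{0,1\}^T$ and $x_t=0$ whenever $\lambda_t=0$.

**Lemma 7.** If $x$ is admissible with sum $k$, then $\nu(g\Delta^k)\le V(x)$. For all large $p$ and $0\le k\le T$,
$$\nu(g\Delta^k)\ge\min\Big\{V(x):x\in\mathbb Z^T,\ \sum x_t=k\Big\}.$$

*Proof.* For the upper bound, insert $\Delta^{x_t}$ after $\eta_t$, applying $\tau$ to later factors as required. Each inserted $\Delta$ consists of a half twist of each group and a positive permutation of the groups. The middle half twist absorbs $\eta_t$. The other two slide along their groups to $\gamma_{t-1}$ and $\gamma_t$. So $\gamma_t$ receives $x_t+x_{t+1}$ half twists. Rewriting it optimally gives a word with $V(x)$ negative letters.

For the lower bound, take a word $\beta$ for $g\Delta^k$ with fewest negative letters. It has at most $V(0)$ of them. Below, "bounded" means bounded independently of $p$.

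*Synchronization.* Delete the right group. Between the factors of $g$, each left position is occupied by at most $Q_0$ different strands, and each middle position by at most two. So at most $2Q_0(2Q-1)$ pairs have unbounded crossing number. This is less than half of all pairs. By (3.1), the restrictions of $\beta$ and of the defining word of $g$ both have bounded excess. Their lengths are $O(p)$.

By Lemma 5(b), for each odd $t$ there is a time when the restricted prefix of $\beta$ equals a restricted prefix of $g$ times $\Delta^{y_t}$. This prefix of $g$ ends after between $3p/8$ and $5p/8$ copies of $w$ in $S_t$. The integer $y_t$ is bounded, because two strands in one group cross boundedly often in $\beta$. Deleting the left group gives such times for even $t$.

*These times occur in order.* Keep only the last strand of each group. Then $g$ becomes
$$P=\sigma_1^{2p}\sigma_2^{2p}\sigma_1^{2p}\cdots,$$
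which has a unique positive word. Every prefix $y$ of the restricted $\beta$ satisfies $1\preceq y\Delta^j\preceq P\Delta^{j'}$, with $j=V(0)$ and $j'=2j+k$. The prefix $y'=y\Delta^j\wedge P$ of $P$ then satisfies $y'\preceq y\Delta^j\preceq y'\Delta^{j'}$. So the crossing numbers of $y$ and $y'$ differ boundedly.

At the $t$th synchronization time, the crossing number of the pair twisted by $S_t$ forces $y'$ to end well inside the $t$th syllable of $P$. More precisely,
$$|e(y)-(2t-1)p|\le p/4+O(1).$$
The exponent sum can decrease only boundedly along $\beta$. So the times are ordered.

*Counting.* Put $y_0=0$, $y_T=k$ and $x_t=y_t-y_{t-1}$. Times $0$ and $T$ are the two ends of $\beta$. Between times $t-1$ and $t$, the middle group performs $\Delta^{-y_{t-1}}\eta_t\Delta^{y_t}$. Between times $t-1$ and $t+1$, the group carrying $\gamma_t$ performs $\Delta^{-y_{t-1}}\gamma\Delta^{y_{t+1}}$. These braids use disjoint sets of crossings. So $\beta$ has at least $V(x)$ negative letters. ∎

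Let $s_0=6\Lambda+2\mu$. For $s\in\{s_0,s_0+1\}$, put
$$U_s(x)=2V(x)-2V(0)+s\sum x_t.$$
For admissible $x$, the definitions of $\kappa$ and $\mu$ give
$$U_s(x)=\kappa\,\#\{t:x_t\ne x_{t+1}\}+\sum_t(s-2\mu-2\lambda_t)x_t.\tag{5.1}$$
For arbitrary $x$, let $\bar x$ be the nearest admissible sequence. Then
$$U_s(x)\ge U_s(\bar x)+2\kappa\sum_t|x_t-\bar x_t|.\tag{5.2}$$
Indeed, each unit step from $x_t$ toward $\bar x_t$ lowers $2\chi_t(x_t)+sx_t$ by at least $6\Lambda$, and raises the other terms by at most $4\Lambda$.

**Proof of Theorem A(2).** Take $J$ even. Let $(\lambda_t)$ consist of two runs of $J$ entries $3\Lambda$, with a zero before, between and after them. By (5.1) and (5.2), the minimum of $U_{s_0}$ over sequences of sum $k$ is $2\kappa$ for $0<k\le J$, and $4\kappa$ for $J<k\le2J$.

For even $i,j\in[2,J]$, place $i$ consecutive ones in the first run and $j$ in the second. The word constructed in Lemma 7 splits at the middle zero as $u_iv_j$, with $u_i$ independent of $j$ and $v_j$ independent of $i$. This sequence has $U_{s_0}=4\kappa$. So $u_iv_j$ is a shortest word exactly when $i+j>J$.

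A deterministic automaton recognizing shortest words must therefore distinguish the $J/2$ words $u_i$. Since $J$ is arbitrary, no finite automaton exists. Deleting strands shows that $B_{3Q}\subset B_n$ preserves length, so the conclusion holds for all $n\ge3Q$. ∎

### Placing the chain in a geodesic

Call a word $z$ a **core** if $w^azw^a$ is geodesic for every $a\ge0$.

**Proposition 8.** For every sufficiently large $n$, there is $E_1$ with the following property. For every $J$ there is a core $z$ such that each word $u=w^azw^a$ satisfies $f_u(k)\le E_1$ for some $k\ge k^+(u)+J$.

*Proof.* Assume $J$ is even. Choose $s\in\{s_0,s_0+1\}$ with the parity of $\binom n2$. Let $(\lambda_t)$ have $r$ runs of length $J$, separated and flanked by zeros, where $r$ will depend only on $n$. Within each run use the value $3\Lambda$ if $s=s_0$, and alternate $3\Lambda,3\Lambda+1$ otherwise.

In (5.1), every maximal interval of ones contributes at least $2\kappa-1\ge1$, and a full run contributes $2\kappa$. Put $k_1=rJ$ and
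$$\phi(k)=2\nu(g\Delta_{3Q}^k)-2V(0)+sk.$$
Lemma 7 and (5.2) give
$$\phi(0)=0,\qquad\phi(k)\ge k/J\quad(0\le k\le k_1),\qquad\phi(k_1)\le2\kappa r.$$

Let $b=(\binom n2-s)/2$. Write $b=3t_0^2+t_1^2+\dots+t_4^2$, with $t_0$ maximal. Take three cables of size $t_0$, and two of each size $t_1,\dots,t_4$. They use $(\sqrt3/2)n+O(\sqrt n)$ strands. Let $\Omega$ be the product of the full twists of these five families of parallel cables. Exactly $b$ pairs cross in $\Omega$, each twice.

For large $n$, we can place $g$ and $\Omega^{-k_1/2}$ side by side, with at least $3Q+11$ spare strands. Conjugate by a fixed shuffle that inserts a spare strand between any two cables or strands of $g$. Call the result $g'$, and put $g_a=w^ag'w^a$.

The copies of $w$ create no crossings between strands of $g$, and none in the $b$ pairs linked by $\Omega$. Define
$$\Psi_a(k)=\ell(g_a\Delta^k)-e(g_a)-2V(0)-2bk_1.$$
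Counting separately the crossings among the strands of $g$ and among the other strands gives
$$\nu(g_a\Delta^k)\ge\nu(g\Delta_{3Q}^k)+\sum_{i<j\text{ outside }g}\max\{0,-c_{ij}(g_a)-k\}.$$
It follows that
$$\Psi_a(k)\ge\begin{cases}0&k<0,\\ k/J&0\le k\le k_1,\\ r&k>k_1.\end{cases}$$
In the middle range the bound is $\Psi_a\ge\phi$. For $k<0$, use that at least $\binom{n-3Q}2-n\ge\frac12\binom n2$ pairs outside $g$ have $c_{ij}\le0$. For $k>k_1$, use $\binom n2\ge2\binom{3Q}2$.

Conversely, $\Omega\Delta_{3Q}^2$ is a product of two divisors of $\Delta$, so it divides $\Delta^2$. Hence
$$\Psi_a(0)\le C_0,\qquad\Psi_a(k_1)\le2\kappa r+C_0,$$
where $C_0$, twice the length of the shuffle, depends only on $n$.

The integer $d(1,g_a)-2a|w|$ is nonincreasing in $a$ and bounded below. So it is constant from some $a_1$ on. A geodesic word from $1$ to $g_{a_1}$ is therefore a core $z$, after appending half a period if its continuation reads $\tau(w)$. Up to a translation and an additive constant, $f_{w^azw^a}$ differs from $\Psi_{a+a_1}$ by at most $|w|$.

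Take $r=C_0+2|w|+1$. In the coordinates of $\Psi$, every minimizer is at most $(r-1)J=k_1-J$. The value at $k_1$ exceeds the minimum by at most $E_1=(2\kappa+1)r$. ∎

## 6. Renewal

Let $n\ge5$. Let $\mathcal L$ consist of the shortlex-least word from $1$ to each vertex of $\Gamma$. This language is closed under taking subwords. Let $\rho<1$ be the radius of convergence of its generating series.

The *weight* of a set of words is $\sum\rho^{|u|}$. By Theorem B and submultiplicativity,
$$1\le\text{weight}\{u\in\mathcal L:|u|=m\}\le C.\tag{6.1}$$

Fix an integer $E_0\geq 0$, take a sufficiently large even $N$, and put $W=w^N$. In this section, constants without a subscript $N$ do not depend on $N$.

Write $v_t$ for the prefix of length $t$ of a word $v$. A geodesic word $v$ is *strictly right good* if it begins with $W$ and
$$\|v_t\|\ge t/N^2\qquad(|W|\le t\le|v|).$$
A geodesic word is **right good** if it has the form $w^av$, with $a\ge0$ and $v$ strictly right good. Define **left good** symmetrically, using suffixes. A prefix of a right good word is right good if its length is at least $|W|$, and symmetrically for left good words.

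A **cut** of $u\in\mathcal L$ is a factorization into a left good word followed by a right good word.

**Lemma 9.** If $v$ is right good and $t\ge|W|$, then
$$\pi(v_t)\ge3N/4,\qquad\|v_t\|\ge t/N^2-C,\qquad(v_t|v)_1\ge t/(2N^2)-N^2.$$
The symmetric statements hold for left good words.

*Proof.* Suppose first that $v$ is strictly right good. For $t\le t'$, Lemma 4 gives
$$(v_t|v_{t'})_1\ge\|v_t\|-C\log(t'+2).$$
For $N^4\le t\le t'\le2t$, the right side is at least $t/(2N^2)$. Apply hyperbolicity along $t,2t,4t,\dots$. Since these bounds grow geometrically, we get $(v_t|v_{t'})_1\ge t/(2N^2)-C$ for all $t'\ge t\ge N^4$.

Also $(W|v_t)_1\ge\|W\|-C\log N$ for $|W|\le t\le N^4$. By the previous estimate, this extends to all $t\ge|W|$. So $\pi(v_t)\ge N-C\log N$.

Prepending $w^a$ adds $a$ to $\pi$, and adds $\|w^a\|+O(1)$ to the other two quantities. This gives the general case, the claims being clear for prefixes on the axis. ∎

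**Lemma 10.** Let $u=u_1u_2$, with $u_1$ left good and $u_2$ right good. Let $p$ be the vertex at the junction, and measure height along $[1,u]$.

- (a) Let $\beta$ be a path of length $m$ with the same ends as $u$, and put $H=C(N+\log(m+2))$. Consider its portion between first reaching heights $h(p)-H$ and $h(p)+H$, extended to the relevant end if a height is out of range. If this portion is geodesic, it contains $p$.
- (b) The word $u$ is geodesic. If $u_1,u_2\in\mathcal L$, then $u\in\mathcal L$.
- (c) If $f_u(k)\le E_0$, then $f_u(k)=f_{u_1}(k_1)+f_{u_2}(k_2)$ for some $k_1+k_2=k$.

*Proof.* Translate $p$ to $1$, and normalize $h(p)=0$. By Lemma 9, the $X$-geodesic between the ends passes within $C$ of $w^i$ for $|i|\le2N/3$. The same lemma shows that the path $\alpha=u$ satisfies $A_j\le CN^2(j+N^2)$.

Suppose the indicated portion of $\beta$ has excess at most $E_0$. Apply (4.2) with $j=CN$ and $J=j+C\log(m+2)$. We obtain a subpath of length at most $CN^4$ going from $\pi\le-N/2$ to $\pi\ge N/2$.

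Put $K=\lceil C\log N\rceil$. Split this subpath when $\pi$ first reaches successive multiples of $4K$, and apply Lemma 5(a) to each piece. We obtain successive visits to vertices $w^{a_i}$, with $2K\le a_{i+1}-a_i\le6K$, extending beyond $[-N/3,N/3]$. At most $E_0$ of the connecting subpaths are not geodesic. The others follow the axis. If the excess is zero, this proves (a).

Every geodesic with these ends therefore passes through $p$. This gives (b).

For (c), let $\beta$ be a shortest word for $u\Delta^k$. Take a visit to $w^a$ with $-6K\le a\le0$. Since $N/K$ is much larger than $E_0$, some later stretch follows the axis for $6K$ periods. Move $-a$ of these periods back to the visit to $w^a$, applying $\tau$ to them if necessary. The intervening word has the form $\Delta^iw^j\Delta^l$ as a braid, so this changes neither the total braid nor the length. The new path visits $p$. Now use (3.2). ∎

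**Lemma 11.** If $Wb$ is left good, and $bW$ and $v$ are right good, then $bv$ is right good. The symmetric statement also holds. If $b$ is not a power of $w$, then $|b|\ge2|W|-2|w|$.

*Proof.* The word $Wbv$ is geodesic by Lemma 10. The claim is clear if $b$ is a power of $w$.

Otherwise, remove initial copies of $w$ from $b$ so that $bW$ is strictly right good. The word $WbW$ begins and ends with $W^2$. Since $w$ is not a proper power, these occurrences overlap in fewer than $2|w|$ letters. This gives the length bound, and shows that $b$ is left good.

For $t\ge|W|$, Lemma 9 gives $\pi(b^{-1})\le-3N/4$ and $\pi(v_t)\ge3N/4$. Hence
$$\|bv_t\|\ge\|bw^{-N/2}\|+\|w^{N/2}\|+\|v_t\|-C\ge\frac{|b|+t}{N^2}+cN-C.$$
Shorter prefixes of $bv$ are prefixes of $bW$. ∎

**Lemma 12.** Consider the words of length $m$ in $\mathcal L$ whose cuts, if any, all lie within $|W|$ of an end. Their weight is at most $C_Ne^{-c_Nm}$.

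*Proof.* **Step 1: slow words are rare.** We show that, for some $\epsilon>0$,
$$\text{weight}\{u\in\mathcal L:|u|=m,\ \|u\|<\epsilon m\}\le Ce^{-cm}.\tag{6.2}$$
By Lemma 1(a) and averaging over lengths, there are arbitrarily large $m_0$ for which the words of length $m_0$ with $\|u\|\le8\epsilon m_0$ have weight at most $C\epsilon$.

Split a word into $r$ pieces $u_i$ of length $m_0$ and a shorter remainder. Repeated bisection and Lemma 4 give $\|u\|\ge\sum\|u_i\|-Cr\log m_0$. For large $m_0$, the inequality $\|u\|<\epsilon|u|$ therefore forces at least half the pieces to satisfy $\|u_i\|\le8\epsilon m_0$. By (6.1), such words have weight at most $C^{r+1}(C\epsilon)^{r/2}$. A small $\epsilon$ gives (6.2).

Call $u\in\mathcal L$ *slow* if $|u|\ge N^2$ and $\|u\|<\epsilon|u|$. If the centre of an occurrence of $W^2$ is not a cut, then a slow word starts or ends there. Indeed, by Lemma 4 the inequality defining strict goodness cannot fail at a length below $N^2$.

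**Step 2: words avoiding $W^2$ are rare.** By Lemma 1(b), there is $T\in[N^2,e^{CN}]$ for which the $4N$-free words of length $T$ have weight at most $e^{-N}$.

Suppose a word of length $T$ is not $4N$-free and has no slow subword. After translation, it runs from $\pi\le-4N$ to $\pi\ge4N$. By Lemma 4, its first vertices with $\pi\ge-3N$ and $\pi\ge3N$ lie within $X$-distance $CN$ of $w^{-3N}$ and $w^{3N}$. The subword between them is not slow, so it has length less than $N^2$. Apply Lemma 5(a) near $w^{-2N}$ and $w^{2N}$, and then Lemma 2(a). They show that this subword contains $W^2$.

So the weight of the words of length $T$ avoiding $W^2$ is at most $e^{-N}+CTe^{-cN^2}$. This tends to zero as $N\to\infty$.

**Step 3: covering.** Divide a word as in the statement into $r$ cells of length $T$, the last possibly shorter. A *bad stretch* is either a full cell avoiding $W^2$, or a union of $j$ consecutive cells containing a slow word of length at least $(j-2)T$. By Steps 1 and 2, the possible words on a given bad stretch of $j$ cells have weight at most $\eta^j$, where $\eta\to0$ as $N\to\infty$.

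All but three cells are covered by bad stretches. A minimal cover by intervals splits into two disjoint families, so a disjoint family covers at least $(r-3)/2$ cells. There are at most $3^r$ such families. Apply (6.1) to the gaps. The total weight is at most $C^r\eta^{(r-3)/2}$, which decays exponentially when $N$ is large. ∎

**Proposition 13.** There are sets of words $\mathcal A,\mathcal B,\mathcal C$ such that the words of $\mathcal L$ having a cut are exactly the products
$$u=\mathsf a\,\mathsf b_1\cdots\mathsf b_r\,\mathsf c\qquad(r\ge0,\ \mathsf a\in\mathcal A,\ \mathsf b_i\in\mathcal B,\ \mathsf c\in\mathcal C).\tag{6.3}$$
This factorization is unique, and its junctions are cuts. Each *block* $\mathsf b\in\mathcal B$ is a right good core. The generating series of $\mathcal A,\mathcal B,\mathcal C$, and of the words without cuts, have radius of convergence greater than $\rho$.

*Proof.* Define $\mathcal A_0,\mathcal B_0,\mathcal C$ by requiring that $\mathsf aW$, $W\mathsf bW$, $W\mathsf c$, respectively, belong to $\mathcal L$ and have cuts exactly at the displayed junctions. We require $\mathsf b$ to be nonempty.

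Split a word at all its cuts. Lemma 11 shows that an additional cut in one of these padded pieces would be a cut of the whole word. So the pieces belong to the stated sets. Conversely, Lemmas 10(b) and 11 show inductively that any such product lies in $\mathcal L$ and has cuts at its junctions. Any further cut would restrict to a cut of a padded piece.

The word $w$ belongs to $\mathcal B_0$. Put $\mathcal A=\mathcal A_0w^*$ and $\mathcal B=(\mathcal B_0\setminus\{w\})w^*$. By Lemma 11 every block has length at least $|W|$, so it is right good. It is a core because it can be surrounded by arbitrarily many factors $w$. Convergence follows from Lemma 12. ∎

Lemma 10(c) can be applied successively at all junctions of (6.3). In particular, $k^-$, $k^+$ and $D$ are additive over the factors.

**Lemma 14.** Let $z$ be a core. For large $a$, the value $D(w^azw^a)$ is a constant $D_\infty(z)$. Moreover, the word of $\mathcal L$ with the same endpoint as $w^azw^a$ has a factorization (6.3) in which $\mathsf a$ and $\mathsf c$ are subwords of powers of $w$.

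*Proof.* By Lemma 4, every subword $v$ of $w^azw^a$ satisfies $\|v\|\ge c|v|-C_z$. So at every period boundary far enough from $z$, and at least $|W|$ from the ends, the two sides are left good and right good. By Lemma 10, all geodesics with the same ends pass through these vertices. With Lemma 2(a), this proves the first claim.

It also shows that the shortlex word is periodic outside a fixed middle part, with period $w$ or its shift $\tau(w)$. That middle part, extended by half a period if necessary, is again a core. Applying the same observation to it proves the second claim. ∎

## 7. Proof of transcendence

Take $n$ large enough for Proposition 8. The numbers $D_\infty(z)$ do not depend on the parameters of §6. If one of them is positive, let $q$ be such a value. Otherwise put $q=1$. Now apply §6 with
$$E_0=\max\{E_1,\ q\tbinom n2\}.$$
Constants may from now on depend on $N$.

By Lemmas 14 and 2(a), either $D$ vanishes on all blocks, or some product of blocks $z_1$ has $D(z_1)=q$. In the first case let $z_1$ be empty.

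Proposition 8 and Lemmas 14, 10(c) and 2(a) also give the following. For infinitely many positive integers $J$, there is a product of blocks $y_J$ with
$$f_{y_J}\big(k^+(y_J)+J\big)\le E_1.\tag{7.1}$$
Indeed, removing the periodic end factors reduces the distance beyond $k^+$ by at most $E_1$.

Every braid is uniquely $u\Delta^k$ with $u\in\mathcal L$. Hence
$$F_n(\zeta)=\sum_{u\in\mathcal L}\zeta^{|u|}\Phi_u(\zeta),\qquad\Phi_u(\zeta)=\sum_{k\in\mathbb Z}\zeta^{f_u(k)}.$$
For $\zeta$ near $\rho$, (3.2) gives $|\Phi_u|\le C(|u|+1)$. So $F_n$ has radius of convergence $\rho$, and the words without cuts contribute a function holomorphic at $\rho$.

### The main term

For $i\in\mathbb Z/q$, let $\delta_u(i)=\min_{k\equiv i}f_u(k)$. These values are at most $E_0$. By Lemma 10(c), $\delta_u$ is obtained from the factors of $u$ by the commutative, associative operation
$$(\delta*\delta')(i)=\min_j\big(\delta(j)+\delta'(i-j)\big).$$
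There are finitely many possible functions, and adding a block can only decrease them. Choose a product of blocks $z_0$ with $\delta_{z_0}$ minimal. Then $\delta_{z_0}*\delta_{\mathsf b}=\delta_{z_0}$ for every block $\mathsf b$.

So if the block sequence of $u$ contains $z_0$, then $\delta_u=\delta_{\mathsf az_0\mathsf c}$. This function is invariant under translation by any zero of any $f_{\mathsf b}$: such a translation cannot increase it, and has finite order. Put
$$\omega_{\mathsf a,\mathsf c}(\zeta)=\frac1q\sum_{i\in\mathbb Z/q}\zeta^{\delta_{\mathsf az_0\mathsf c}(i)},\qquad R_u=\Phi_u-\omega_{\mathsf a,\mathsf c}D(u).$$

Let $B(\zeta)$ be the generating series of $\mathcal B$. By (6.1) and Proposition 13, $B(\rho)=1$. Since $D$ is additive and at most linear in length, the sum
$$\sum_{u\text{ with a cut}}\zeta^{|u|}\omega_{\mathsf a,\mathsf c}(\zeta)D(u)$$
is a function holomorphic at $\rho$ divided by $(1-B)^2$. Consequently
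$$F_n(\zeta)=F_*(\zeta)+Z(\zeta)\,\mathbb E_\zeta[R_u],\tag{7.2}$$
where $F_*$ is meromorphic at $\rho$. Here $Z(\zeta)$ is the generating series of the words with cuts, which has a simple pole at $\rho$. The expectation gives each such word probability $\zeta^{|u|}/Z(\zeta)$.

Under this law, the number $r$ of blocks is geometric, with mean comparable to $(\rho-\zeta)^{-1}$. Given $r$, the factors are independent. Their lengths have exponential tails, uniformly as $\zeta\uparrow\rho$.

Let $M(u)$ be the largest length of a factor. Call $u$ *typical* if its block sequence contains $z_0$ and, disjointly, at least $C_2M(u)$ disjoint copies of $z_1$, where $C_2$ is a large constant. Given $r$, the probability of being atypical is at most $Ce^{-cr}$. Since $|R_u|\le C(|u|+1)$, atypical words contribute $O(1)$ to $\mathbb E_\zeta[R_u]$.

### The remainder tends to infinity

We first show that a typical word satisfies
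$$\sum_{k=k^-(u)}^{k^+(u)}\zeta^{f_u(k)}\ge\omega_{\mathsf a,\mathsf c}D(u)-C(|\mathsf a|+|\mathsf c|).\tag{7.3}$$
This is immediate if $D$ vanishes on blocks.

Otherwise, set aside one copy of $z_0$. Let $Y$ be the set of sums obtained by choosing an extreme zero for each of $t\ge C_2M(u)$ copies of $z_1$, and any zero for each remaining block. Then $Y$ is a union of progressions $y+\{0,q,\dots,tq\}$, whose starting points have gaps at most $4M(u)$. It lies in $[k^-(u),k^+(u)]$ and has diameter $D(u)-D(\mathsf az_0\mathsf c)$.

Put $P=2|\mathsf az_0\mathsf c|+E_0$. For large $C_2$, each integer $k\in[\min Y+P,\max Y-P]$ lies in $[y+P,y+tq-P]$ for one of these progressions. Choose $k'\equiv k-y\pmod q$ minimizing $f_{\mathsf az_0\mathsf c}$. By (3.2), $|k'|\le P$, so $k-k'\in Y$. Lemma 10(c) and (3.2) now give
$$f_u(k)\le f_{\mathsf az_0\mathsf c}(k')=\delta_u(k-y)=\delta_u(k).$$
Summing over these $k$ proves (7.3).

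Next, if the block sequence of $u$ contains $y_J$, then (7.1) gives $f_u(k^+(u)+J)\le E_1$. Each such $J$ adds at least $\zeta^{E_1}$ to $\Phi_u$, outside the range of (7.3). Any fixed finite collection of the $y_J$ occurs with probability tending to 1 as $\zeta\uparrow\rho$. Since $\mathbb E_\zeta(|\mathsf a|+|\mathsf c|)$ is bounded, we conclude that
$$\mathbb E_\zeta[R_u]\longrightarrow+\infty.\tag{7.4}$$

### The remainder grows slowly

Suppose $f_u(k)=E$, and let $\beta$ be a shortest word for $u\Delta^k$. To each junction of $u$ associate the portion of $\beta$ in Lemma 10(a), with $H\le C\log(|u|+E+2)$.

By Lemma 9, consecutive junctions differ in height by at least 1. So portions belonging to junctions more than $2H$ apart in the sequence are edge-disjoint. Hence at most $(2H+1)E$ portions are not geodesic.

Among the remaining junctions, choose a maximal family whose members are more than $2H$ apart. The path $\beta$ visits them in order. They split $u$ into pieces $u_i$, with
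$$k=\sum k_i,\qquad\sum f_{u_i}(k_i)\le E.$$
At most $E$ terms of the second sum are nonzero, and the corresponding pieces contain at most $CHE$ factors in total. For these pieces, bound $|k_i|$ by (3.2). For the others, $k^-(u_i)\le k_i\le k^+(u_i)$. Therefore
$$\operatorname{dist}\big(k,[k^-(u),k^+(u)]\big)\le CE\,M(u)\log(|u|+E+2).$$

Sum over $E$ with weights $\zeta^E$. The integers outside $[k^-(u),k^+(u)]$ contribute at most $CM(u)\log(|u|+2)$ to $\Phi_u$. For typical $u$, those inside contribute at most $\omega_{\mathsf a,\mathsf c}D(u)+q$. The exponential tails of the factors now give
$$\mathbb E_\zeta[R_u]\le C\log^2\frac1{\rho-\zeta}.\tag{7.5}$$

### Conclusion

Suppose $F_n$ were algebraic. By (7.2), $\mathbb E_\zeta[R_u]$ would have a convergent Puiseux expansion in $\rho-\zeta$. By (7.4), its leading exponent would be negative. This contradicts (7.5), and proves Theorem A(1). ∎
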